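\documentclass[11pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\divx}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dmu}{\,\mathrm d\mu}
\newcommand{\loc}{\mathrm{loc}}

\title{The stress in the scalar Hencky model is continuous\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stress in the three-dimensional scalar Hencky model of perfect plasticity is continuous. The equation is the Poisson equation where the gradient is small and the one-Laplace equation where it is large, and the displacement may jump. We show that the stress is continuous across the elastic--plastic interface and across jumps, with a modulus that depends only on the data and not on the displacement. The same theorem gives continuity of the current density in the variational inequality with constraint $|\curl H|\le1$. The statement is false in dimension eight and higher. The proof combines De Giorgi's truncation for an approximating problem with an alternative based on the size of a superlevel set of the gradient.
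\end{abstract}

\section{Introduction}

This paper concerns the degenerate elliptic equation
\begin{equation}\label{eq:main}
-\divx\left(\frac{\nabla u}{\max\{1,|\nabla u|\}}\right)=f\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^3$ is open, $u$ is an unknown scalar function, and $f$ is locally Lipschitz. It is the Euler--Lagrange equation of
\begin{equation}\label{eq:functional}
\int F(Du)-\int fu\dx,\qquad
F(\xi):=\begin{cases}|\xi|^2/2&(|\xi|\le1),\\ |\xi|-1/2&(|\xi|\ge1).\end{cases}
\end{equation}
Since $F$ grows linearly, the natural space is $BV$. If $Du=\nabla u\dx+D^su$ is the Lebesgue decomposition, then $F(Du)$ denotes the measure $F(\nabla u)\dx+|D^su|$. The \emph{stress} of $u$ is
\[
\sigma:=S(\nabla u),\qquad S(\xi):=DF(\xi)=\frac{\xi}{\max\{1,|\xi|\}}.
\]

In the elastic zone $\{|\nabla u|<1\}$, equation \eqref{eq:main} reads $-\Delta u=f$. In the plastic zone it reads $-\Delta_1u=f$, where $\Delta_1u=\divx(\nabla u/|\nabla u|)$, and there is no diffusion in the direction of $\nabla u$. For instance, if $f=0$, then $u=g(x_3)$ is a local minimizer for every increasing $g$ with $g'\ge1$, even if $g$ has jumps. So regularity can only be expected of $\sigma$. It is classical that $\sigma\in W^{1,2}_\loc$, and that $\sigma$ is continuous in an open set outside which $|\sigma|=1$ almost everywhere. In the plane, full continuity follows from the theory of elastic--plastic torsion. To our knowledge, continuity of $\sigma$ has remained open in three dimensions, even for $f=0$. We prove it here.

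\subsection{The strategy}

Our result for the model case is as follows.

\begin{theorem}\label{thm:model}
Let $\Omega\subset\R^3$ be open and $f\in W^{1,\infty}_\loc(\Omega)$. If $u\in BV_\loc(\Omega)$ is a local minimizer of \eqref{eq:functional}, then its stress $\sigma$ has a continuous representative.
\end{theorem}

The starting point is Tsubouchi's proof \cite{T} that solutions of $-\Delta_1u-\Delta_pu=f$ are $C^1$. There the ellipticity ratio blows up at $\nabla u=0$. He truncates the gradient at a distance $\delta$ from this point and proves estimates for a relaxed equation. The estimates may deteriorate as $\delta\to0$, but they are uniform in the relaxation parameter. The measure of a superlevel set of the gradient decides which of two arguments applies. Continuity follows on letting $\delta\to0$.

We follow this scheme. For $p=2$, his density is the sum of $|\xi|$ and $|\xi|^2/2$, while our $F$ is their infimal convolution. The degenerate set is therefore no longer a point but the whole of $\{|\xi|\ge1\}$, and no truncation can avoid it. We use truncation in two other ways.

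First, we truncate away from the \emph{fibres} of $S$. For a unit vector $e$, the fibre $S^{-1}(e)$ is a ray, and its neighbourhoods $\{S\cdot e\ge1-\kappa\}$ are convex. Averaging the energy inequality over the half-spaces that miss such a set controls the full gradient of the stress at a distance $\gamma$ from the set, at the price of a power of $\gamma$. This suffices for De Giorgi's iteration on the graph of $u$. Hence a stress that is close to a constant in measure is close to it pointwise.

Second, we truncate away from the yield surface $\{|\xi|=1\}$, and measure the superlevel set $\{|\nabla u|>1+\delta\}$. If it is negligible for every $\delta$, then $u$ is almost harmonic. If not, we use that on this set the level surfaces of $u$ do not interact. They are two-dimensional, so a logarithmic cutoff shows that the set extends along them without boundary. In the limit it yields a plane through which the flux of $\sigma$ is maximal. In $\R^3$ this forces $\sigma$ to be constant.

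\subsection{Models and comparison with related work}

The functional \eqref{eq:functional} is the scalar version of Hencky's model of perfect plasticity; see \cite{HK,KT}. In two dimensions it describes anti-plane shear. In three dimensions it also describes a conductor in which the current density saturates. In imaging, $F$ is known as the Huber regularization of total variation.

A closely related problem is Bean's critical-state model of superconductivity \cite{P}. With a positive residual resistivity, its stationary form is a variational inequality for a magnetic field $H$ under the constraint $|\curl H|\le1$; see \cite{MRS}. The current density $\curl H$ then plays the role of $\sigma$.

For the $W^{1,2}_\loc$-regularity of the stress, see \cite{BF,FS}. For regularity in the elastic set, see \cite{HK,AG,FS}. These results do not give continuity at the boundary of the elastic set or inside the plastic set. In the plane, a stream function turns the problem for $\sigma$ into a scalar problem with a gradient constraint, for which $C^1$-regularity goes back to Brezis and Stampacchia \cite{BS}. Babadjian and Francfort \cite{BaF} describe the planar plastic zone by characteristics. In three dimensions there is no scalar stream function.

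Continuity of truncated gradients was proved by Santambrogio and Vespri \cite{SV}, Colombo and Figalli \cite{CF}, and B\"ogelein, Duzaar, Giova and Passarelli di Napoli \cite{BDGP}, on whose work \cite{T} builds. These theorems give information outside a bounded convex set containing the degeneracy. Here the convex hull of the degenerate set is the whole space. The results of De Silva and Savin \cite{DS}, Lacombe \cite{L}, and Lamy and Tione \cite{LT} allow larger degenerate sets, but concern Lipschitz solutions in the plane. Mooney \cite{M} treats Lipschitz minimizers in higher dimensions when the degenerate set is small, and shows that strict convexity alone does not give $C^1$-regularity.

Several of our tools are borrowed. De Giorgi's iteration on the graph of a solution comes from gradient estimates for minimal graphs \cite{BDM}. The logarithmic cutoff is the one used for stable minimal surfaces \cite{FCS}, and its use on level sets is in the spirit of \cite{SZ}. Our relaxed densities are those of limiting strain elasticity \cite{BBMS}. The last step of Lemma \ref{lem:rigid} is a rigidity property of divergence-free fields of the kind studied by Leonardi and Saracco \cite{LS}.

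\subsection{The general result and outline of the paper}

We formulate the problem in terms of the stress alone. This covers both models and requires no displacement field.

\begin{definition}\label{def:stress}
Let $f\in L^\infty_\loc(\Omega)$ and $b\in L^2_\loc(\Omega;\R^3)$. A measurable field $\sigma$ is an \emph{equilibrium stress} for $(f,b)$ if $|\sigma|\le1$, $-\divx\sigma=f$, and
\begin{equation}\label{eq:VI}
\int(\sigma-b)\cdot\varphi\dx\ge0
\end{equation}
for every divergence-free $\varphi\in L^\infty(\R^3;\R^3)$ that is supported in a closed ball contained in $\Omega$ and satisfies $|\sigma+\varphi|\le1$ in $\Omega$.
\end{definition}

Formally this means that $\sigma=S(\nabla u+b)$ for some $u$.

\begin{theorem}\label{thm:general}
Let $\Omega\subset\R^3$ be open, and let $\sigma$ be an equilibrium stress for $(f,b)$. Assume that $|f|$, $|\nabla f|$ and $|\curl b|$ are bounded by $\Lambda$ in $\Omega$. Then $\sigma$ has a continuous representative. Moreover, for all $\delta,d>0$ there is $r_0=r_0(\delta,d,\Lambda)\in(0,d)$ such that
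\[
|\sigma(x)-\sigma(y)|\le\delta\quad\text{whenever }\dist(x,\R^3\setminus\Omega)\ge d\text{ and }|x-y|\le r_0.
\]
\end{theorem}

\begin{corollary}\label{cor:bean}
Let $g\in L^\infty_\loc(\Omega;\R^3)$, and let $H\in L^2_\loc(\Omega;\R^3)$ satisfy $|\curl H|\le1$. Assume that
\[
\int\curl H\cdot\curl\Psi\dx\ge\int g\cdot\Psi\dx
\]
for every compactly supported $\Psi\in W^{1,2}(\Omega;\R^3)$ with $|\curl(H+\Psi)|\le1$. Then $\curl H$ is continuous in $\Omega$.
\end{corollary}

Applying Theorem \ref{thm:general} to $\sigma(Rx)$ with $R\to\infty$, we also see that every equilibrium stress in $\R^3$ with $f=0$ and $b=0$ is constant.

\begin{remark}
Some restriction on the dimension is necessary. Each side of the Simons cone in $\R^8$ is foliated by the dilates $\lambda\Sigma_\pm$, $\lambda>0$, of a smooth area-minimizing hypersurface. On $\Sigma_\pm$ the support function $|y\cdot\nu(y)|$ is positive and bounded \cite{BDG,HS}. Set $u=\pm a\lambda$ on $\lambda\Sigma_\pm$, and $u=0$ on the cone. Then $u\in W^{1,1}_\loc$ has least gradient, and $|\nabla u|=a/|y\cdot\nu(y)|\ge1$ if $a$ is large. Since $F(\xi)\ge|\xi|-1/2$, with equality for $|\xi|\ge1$, the function $u$ is a local minimizer of \eqref{eq:functional} with $f=0$. Its stress is the unit normal of the foliation, which is $0$-homogeneous and not constant. So Theorem \ref{thm:model} fails in $\R^n$ for $n\ge8$. We do not decide the cases $4\le n\le7$, and we make no claim about the tensorial Hencky model.
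\end{remark}

Section \ref{sec:approx} introduces the relaxed problems, states three a priori propositions, and deduces the main results from them. Section \ref{sec:weak} proves the first proposition, a De Giorgi-type lemma. Section \ref{sec:limits} proves the other two, which treat the elastic and the plastic alternative. The appendix (Section \ref{sec:appendix}) constructs smooth solutions of the relaxed problems.

\section{The approximation scheme}\label{sec:approx}

\subsection{Notation}

We write $B_r(x)$ for an open ball in $\R^3$, $B_r:=B_r(0)$, and $T_L(y):=\max\{-L,\min\{y,L\}\}$. The letter $C$ denotes an absolute constant unless other dependences are indicated. For an even integer $s\ge2$ we set
\[
m_s(\xi):=(1+|\xi|^s)^{1/s},\qquad S_s(\xi):=\frac{\xi}{m_s(\xi)}.
\]
These maps are smooth, and $|S_s|<1$.

A \emph{regular solution} with exponent $s$ is a triple $(u,b,f)$ of smooth functions on a ball such that
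\begin{equation}\label{eq:relaxed}
-\divx\sigma=f,\qquad\text{where }\xi:=\nabla u+b\text{ and }\sigma:=S_s(\xi).
\end{equation}
With it we associate
\[
V:=|\xi|,\qquad m:=m_s(\xi),\qquad \A:=DS_s(\xi),\qquad Q:=\sum_{i=1}^3\A\nabla\xi^i\cdot\nabla\xi^i,
\]
the measure $\mathrm d\mu:=m\dx$, and the sets
\[
\mathcal C_r:=\{x\in B_r: |u(x)|<r\}.
\]
If $|b|\le1$, then $\mu$ is comparable to the area measure on the graph of $u$, and $\mathcal C_r$ is the projection of the part of the graph that lies in a cylinder.

\subsection{Estimates on the relaxed mappings}

Since $(1+1/s)^s\ge2$ and $m-V$ is decreasing in $V$, we have
\begin{equation}\label{eq:m}
\max\{1,V\}\le m\le\max\{1,V\}+\frac1s,\qquad m-V\le1,\qquad |S_s-S|\le\frac1s.
\end{equation}
From $m(1-|\sigma|^2)\le2(m-V)$ and $|\sigma|\le V$ it follows that
\begin{equation}\label{eq:defect}
m-\sigma\cdot\xi=m(1-|\sigma|^2)\le\min\Big\{2,\ 2(1-|\sigma|)+\frac2s\Big\}.
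\end{equation}
With $\nu:=\xi/V$, a direct computation gives
\begin{equation}\label{eq:A}
\A=\frac1m\big(I-\nu\otimes\nu+m^{-s}\,\nu\otimes\nu\big),
\end{equation}
and $\A=I$ where $\xi=0$. In particular,
\begin{equation}\label{eq:Abounds}
0<m\A\le I,\qquad m\A\xi\cdot\xi\le m^{2-s}\le1.
\end{equation}
For a constant vector $a$ we have
\begin{equation}\label{eq:commute}
(a\cdot\nabla)\xi=\nabla(a\cdot\xi)+\curl b\times a.
\end{equation}
Hence $\partial_i\sigma=\A(\nabla\xi^i+\curl b\times e_i)$. Also $\nabla V=\sum_i\nu^i\nabla\xi^i$ where $V>0$, so that $\A\nabla V\cdot\nabla V\le Q$. Using \eqref{eq:A} and \eqref{eq:Abounds}, we obtain
\begin{equation}\label{eq:Q}
m|D\sigma|^2\le2Q+C|\curl b|^2,\qquad |\nabla V\times\nu|^2\le mQ.
\end{equation}

Finally, $F(\xi)=\max_{|\tau|\le1}(\tau\cdot\xi-|\tau|^2/2)$, and the maximum is attained at $\tau=S(\xi)$. Therefore the duality gap
\[
G(\xi,\tau):=F(\xi)-\tau\cdot\xi+\tfrac12|\tau|^2\qquad(|\tau|\le1)
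\]
satisfies
\begin{equation}\label{eq:gap}
G(\xi,\tau)\ge\tfrac12|\tau-S(\xi)|^2,\qquad G(\xi,S_s(\xi))\le(S(\xi)-S_s(\xi))\cdot\xi\le\frac1s.
\end{equation}
The last inequality follows from \eqref{eq:m}.

\subsection{Convergence of the approximating stresses}

The following solvability result is proved in the appendix.

\begin{proposition}\label{prop:exist}
Let $B$ be a ball of radius $\rho$, and let $v,b,f$ be smooth on $\overline B$, with $\rho(\|f\|_\infty+1)\le1$. Let $s\ge2$ be even. There is $K$, depending only on $v$, $b$ and $B$, such that for all sufficiently small $\lambda>0$ the problem
\[
-\divx S_s(\nabla u+b)=f-\lambda u\quad\text{in }B,\qquad u=v\quad\text{on }\partial B
\]
has a solution $u\in C^\infty(B)\cap C^2(\overline B)$ with $|u-v|\le K$ and $\lambda|\nabla u|\le\|\nabla f\|_\infty+1$.
\end{proposition}

\begin{proposition}\label{prop:conv}
Under the assumptions of Theorem \ref{thm:general}, let $B\Subset\Omega$ be a ball of radius at most $1/(\Lambda+1)$. There are regular solutions $(u_j,b_j,f_j)$ in $B$, with exponents $s_j\to\infty$, such that
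\[
|\curl b_j|+|f_j|+|\nabla f_j|\le4\Lambda+2,\qquad\sigma_j\to\sigma\quad\text{in }L^2(B).
\]
\end{proposition}

\begin{proof}
The functional $\zeta\mapsto\int_BG(\zeta+b,\sigma)\dx$ is convex and continuous on $L^2(B;\R^3)$. We minimize it over the closed subspace $X:=\{\nabla v:v\in W^{1,2}(B)\}$. Fenchel--Rockafellar duality \cite[Chapter III]{ET} gives
\[
\inf_{v}\int_BG(\nabla v+b,\sigma)\dx
=\max\left\{\int_B\Big((b-\sigma)\cdot\varphi-\tfrac12|\varphi|^2\Big)\dx:\ \varphi\in X^\perp,\ |\sigma+\varphi|\le1\right\}.
\]
The extension by zero of any $\varphi\in X^\perp$ is divergence-free in $\R^3$. By \eqref{eq:VI}, the maximum is therefore zero. Choose $v_j\in C^\infty(\overline B)$ such that $\zeta_j:=\nabla v_j+b$ satisfies $\int_BG(\zeta_j,\sigma)\dx\to0$.

Let $b_j$ be a mollification of $b$ with $\|b_j-b\|_{L^1(B)}\le1/j$. Let $K_j\ge1$ be the constant of Proposition \ref{prop:exist} for $v_j$ and $b_j$. Let $\tilde f_j$ be a mollification of $f$ with $K_j\|\tilde f_j-f\|_{L^\infty(B)}\le1/j$. Apply Proposition \ref{prop:exist} with $s_j=2j$ and with $\lambda_j$ so small that the solution $u_j$ satisfies $K_j\lambda_j|u_j|\le1/j$. Put $f_j:=\tilde f_j-\lambda_ju_j$. Then the stated bounds hold, and $|(f_j-f)(u_j-v_j)|\le2/j$.

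The definition of $G$ gives the identity
\[
G(\xi_j,\sigma)+G(\zeta_j,\sigma_j)=G(\xi_j,\sigma_j)+G(\zeta_j,\sigma)+(\sigma_j-\sigma)\cdot(\xi_j-\zeta_j).
\]
Since $u_j=v_j$ on $\partial B$,
\[
\int_B(\sigma_j-\sigma)\cdot(\xi_j-\zeta_j)\dx=\int_B\big((f_j-f)(u_j-v_j)+(\sigma_j-\sigma)\cdot(b_j-b)\big)\dx\to0.
\]
Together with \eqref{eq:gap}, this shows that $\int_BG(\xi_j,\sigma)\dx\to0$, and hence $S(\xi_j)\to\sigma$ in $L^2(B)$. By \eqref{eq:m}, also $\sigma_j\to\sigma$.
\end{proof}

\subsection{Continuity estimates}

The main a priori estimate involves no bound on $u$ or on $\xi$.

\begin{theorem}\label{thm:apriori}
For every $\delta>0$ there is $R=R(\delta)\ge2$ with the following property. If $(u,b,f)$ is a regular solution in $B_R$ with exponent $s\ge R$, and $|\curl b|+|f|+|\nabla f|\le R^{-2}$, then
\[
\left|\sigma(0)-\fint_{B_1}\sigma\dx\right|\le\delta.
\]
\end{theorem}

It rests on three propositions. To state them, we measure the distance from $\xi$ to a fibre of $S$ by one of two moduli:
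\begin{align}
\omega(\xi)&:=1-S_s(\xi)\cdot e,&&\text{where }|e|=1,\tag{I}\\
\omega(\xi)&:=|\xi-e|,&&\text{where }|e|\le1.\tag{II}
\end{align}
For a regular solution, we also write $\omega$ for the function $x\mapsto\omega(\xi(x))$.

\begin{proposition}[A De Giorgi-type lemma]\label{prop:DG}
For every $\tau\in(0,1/4]$ there is $\varepsilon_*(\tau)>0$, independent of $s$, with the following property. Let $(u,b,f)$ be a regular solution in $B_1$ with $u(0)=0$, and let $|b|$, $|\curl b|$, $|f|$ and $|\nabla f|$ be at most $1$. Let $\omega$ be of type {\rm(I)}, or of type {\rm(II)} with $|e|+2\tau\le1$. If
\[
\mu(\mathcal C_1\cap\{\omega>\tau\})\le\varepsilon_*(\tau),
\]
then $\omega(0)\le2\tau$.
\end{proposition}

We call a sequence of regular solutions $(u_k,b_k,f_k)$ in balls $B_{R_k}$ \emph{admissible} if $R_k\to\infty$, $s_k\to\infty$, $u_k(0)=0$, and
\[
\sup_{B_{R_k}}\big(|b_k|+|\curl b_k|+|f_k|+|\nabla f_k|\big)\to0.
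\]
The associated objects are written $\sigma_k$, $\mu_k$, $\mathcal C_r^k$, and so on. We say that the sequence \emph{flattens} to a vector $e$ with $|e|\le1$ if $\sigma_k\to e$ in $L^1_\loc(\R^3)$ and
\[
\mu_k(\mathcal C^k_1\cap\{\omega_k>\tau\})\to0\quad\text{for every }\tau>0.
\]
Here $\omega_k$ is of type (I) if $|e|=1$, and of type (II) if $|e|<1$.

\begin{proposition}[The elastic alternative]\label{prop:elastic}
Assume that an admissible sequence satisfies
\begin{equation}\label{eq:elastic}
\mu_k(\mathcal C^k_K\cap\{V_k>1+\delta\})\to0\quad\text{for all }K\ge1\text{ and }\delta>0.
\end{equation}
Then a subsequence flattens to some vector $e$ with $|e|\le1$.
\end{proposition}

\begin{proposition}[The plastic alternative]\label{prop:plastic}
Assume that an admissible sequence satisfies
\begin{equation}\label{eq:plastic}
\inf_k\mu_k(\mathcal C^k_K\cap\{V_k>1+3\delta\})>0\quad\text{for some }K\ge1\text{ and }\delta\in(0,1/3).
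\end{equation}
Then a subsequence flattens to some unit vector $e$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Suppose that for some $\delta>0$ there are counterexamples with $R=R_k\to\infty$. Replace $b_k$ by
\[
\tilde b_k(x):=\int_0^1y\,(\curl b_k)(yx)\times x\,\mathrm dy.
\]
This field has the same curl as $b_k$, and $|\tilde b_k|\le1/R_k$. We can therefore modify $u_k$ so that $\xi_k$ is unchanged and $u_k(0)=0$. The resulting sequence is admissible. Either it satisfies \eqref{eq:elastic}, or a subsequence satisfies \eqref{eq:plastic}. In both cases a subsequence flattens to some $e$, and then $\fint_{B_1}\sigma_k\dx\to e$.

Proposition \ref{prop:DG}, applied with arbitrarily small $\tau$, gives $\omega_k(0)\to0$. If $|e|=1$, this implies $\sigma_k(0)\to e$, because $|\sigma_k|\le1$. If $|e|<1$, the same follows from \eqref{eq:m}. This is a contradiction.
\end{proof}

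\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\dist(x_*,\R^3\setminus\Omega)\ge d$ and $\rho:=\min\{d/2,1/(\Lambda+1)\}$. Take the approximations of Proposition \ref{prop:conv} in $B_\rho(x_*)$. Given $\delta>0$, let $R=R(\delta/3)$ and
\[
r:=\min\left\{\frac{\rho}{2R},\ \frac1{(4\Lambda+2)R^2}\right\}.
\]
For $x\in B_{\rho/2}(x_*)$ and large $j$, the triple
\[
y\mapsto\big(r^{-1}u_j(x+ry),\ b_j(x+ry),\ rf_j(x+ry)\big)
\]
satisfies the assumptions of Theorem \ref{thm:apriori}. Letting $j\to\infty$ along a subsequence that converges almost everywhere, we obtain
\[
\left|\sigma(x)-\fint_{B_r(x)}\sigma\,\mathrm dy\right|\le\frac\delta3\quad\text{for a.e. }x\in B_{\rho/2}(x_*).
\]
The average is a Lipschitz function of $x$ with constant $C/r$. As $\delta$ is arbitrary, $\sigma$ agrees almost everywhere with a uniform limit of continuous functions. The continuous representative satisfies $|\sigma(x)-\sigma(y)|\le2\delta/3+C|x-y|/r$ in $B_{\rho/2}(x_*)$, which gives $r_0$.
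\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
It suffices to show that $\sigma$ is an equilibrium stress for $(f,0)$. Let $\eta\in C_c^\infty(\Omega)$. The variations $u+h\eta$ give $-\divx\sigma=f$. The variations $u+h\eta u$ give
\[
\int\eta\,\sigma\cdot\nabla u\dx+\int\eta\,\mathrm d|D^su|=\int u(f\eta-\sigma\cdot\nabla\eta)\dx.
\]
Let $\varphi$ be as in Definition \ref{def:stress} and $\tau:=\sigma+\varphi$. Take $\eta\ge0$ equal to $1$ near the support of $\varphi$, so that $\sigma$ may be replaced by $\tau$ on the right-hand side. If $u_h$ denotes a mollification of $u$, then by $G\ge0$ and Jensen's inequality this side equals
\[
\lim_{h\to0}\int\eta\,\tau\cdot\nabla u_h\dx\le\int\eta\big(F(\nabla u)+\tfrac12|\tau|^2\big)\dx+\int\eta\,\mathrm d|D^su|.
\]
Since $\sigma\cdot\nabla u-F(\nabla u)=|\sigma|^2/2$, we conclude that $\int\eta|\sigma|^2\dx\le\int\eta|\sigma+\varphi|^2\dx$. Replacing $\varphi$ by $h\varphi$ and letting $h\downarrow0$ gives \eqref{eq:VI}.
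\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bean}]
Testing with gradients shows that $\divx g=0$. In a ball $B\Subset\Omega$ we may thus write $g=\curl b$ with $b\in L^2(B;\R^3)$. A bounded divergence-free field $\varphi$ with compact support in $B$ is the curl of some $\Psi\in W^{1,2}$ with compact support in $B$, and then $\int g\cdot\Psi\dx=\int b\cdot\varphi\dx$. Hence $\curl H$ is an equilibrium stress for $(0,b)$ in $B$, and Theorem \ref{thm:general} applies.
\end{proof}

\section{Weak formulations}\label{sec:weak}

Throughout this section $(u,b,f)$ is a regular solution. No constant depends on $s$.

\subsection{A basic energy inequality}

For a compactly supported Lipschitz function $\eta$, we put
\[
\mathcal R(\eta):=m\A\nabla\eta\cdot\nabla\eta+\big(|\curl b|^2+|\nabla f|\big)\eta^2.
\]
We shall use cutoffs of the form $\eta(x)=\tilde\eta(x,u(x))$, where $\tilde\eta=\tilde\eta(x,y)$. Since $\nabla u=\xi-b$, \eqref{eq:Abounds} gives
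\begin{equation}\label{eq:R}
\mathcal R(\eta)\le3|\nabla_x\tilde\eta|^2+3\big(m^{2-s}+|b|^2\big)|\partial_y\tilde\eta|^2+\big(|\curl b|^2+|\nabla f|\big)\tilde\eta^2.
\end{equation}
Thus the cost of localizing in the levels of $u$ is bounded. On $\{V>1+\delta\}$ it is small when $s$ is large and $b$ is small.

\begin{lemma}\label{lem:linear}
Let $p=(a,a_0)\in\R^3\times\R$ with $|p|\le5$, and let $z_p(\xi):=a\cdot\xi+a_0$. Then the function $z=z_p(\xi(x))$ satisfies
\[
\int_{\{z>0\}}\eta^2\,\A\nabla z\cdot\nabla z\dx\le C\int_{\{z>0\}}\mathcal R(\eta)\dmu.
\]
\end{lemma}

\begin{proof}
We differentiate \eqref{eq:relaxed} in the direction $a$. By \eqref{eq:commute},
\[
-\divx\big(\A(\nabla z+\curl b\times a)\big)=a\cdot\nabla f.
\]
Test this equation with $z_+\eta^2$. The Cauchy--Schwarz inequality for the form $\A$ and Young's inequality bound the left-hand side of the claim by
\[
C\int_{\{z>0\}}\big(z^2\A\nabla\eta\cdot\nabla\eta+|\curl b|^2\eta^2+|\nabla f|\,z\,\eta^2\big)\dx.
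\]
Since $z\le10m$ and $m\ge1$, the claim follows.
\end{proof}

A single half-space controls the gradient of only one component of $\xi$. The next lemma recovers all components by averaging.

\begin{lemma}\label{lem:trunc}
Let $\omega$ be of type {\rm(I)} with $0<\kappa\le1/2$, or of type {\rm(II)} with $0<\kappa\le2$. Then, for all $\gamma\in(0,1]$,
\[
\int_{\{\omega\ge\kappa+\gamma\}}Q\,\eta^2\dx\le\frac C{\gamma^6}\int_{\{\omega>\kappa\}}\mathcal R(\eta)\dmu.
\]
\end{lemma}

\begin{proof}
Let $\mathcal K:=\{\zeta\in\R^3:\omega(\zeta)\le\kappa\}$. We first note that there is a unit vector $p_0\in\R^4$ such that
\begin{equation}\label{eq:pointed}
z_{p'}\le0\ \text{ on }\mathcal K\quad\text{whenever }|p'-p_0|\le\tfrac14.
\end{equation}
For type (I), every $\zeta\in\mathcal K$ satisfies $\zeta\cdot e\ge\frac12\max\{1,|\zeta|\}$, and we take $p_0=(-e,0)$. For type (II) we have $\mathcal K\subset\overline{B_3}$, and we take $p_0=(0,-1)$.

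Next, define $\Psi$ on $\R^3\times\R$ by
\[
\Psi(\zeta,w):=\begin{cases}(1-\kappa)(|\zeta|^s+w^s)^{1/s}-\zeta\cdot e&\text{for type (I)},\\ |\zeta-we|-\kappa w&\text{for type (II)}.\end{cases}
\]
This function is convex, positively $1$-homogeneous and $4$-Lipschitz, and $\Psi(\cdot,1)\le0$ on $\mathcal K$. Fix a point $x$ at which $\omega\ge\kappa+\gamma$, and write $\xi=\xi(x)$. Then
\[
\Psi(\xi,1)\ge\gamma m/5.
\]
Indeed, for type (I) we have $\Psi(\xi,1)=m(\omega-\kappa)$. For type (II) we have $\Psi(\xi,1)=\omega-\kappa$ and $m\le4+(\omega-\kappa)$.

Let $p^*$ be a subgradient of $\Psi$ at $(\xi,1)$. By homogeneity, $z_{p^*}\le\Psi(\cdot,1)$, with equality at $\xi$. Also $|p^*|\le4$. For $p'$ as in \eqref{eq:pointed} we have $|z_{p'}(\xi)|\le2m$. Hence $p=p^*+\frac\gamma{20}p'$ satisfies $z_p(\xi)>0$ and belongs to
\[
\mathcal P:=\{p\in\R^4:|p|\le5,\ z_p\le0\text{ on }\mathcal K\}.
\]
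So the set of $p\in\mathcal P$ with $z_p(\xi)>0$ contains a ball of radius $\gamma/80$.

At the point $x$, the map $p\mapsto\A\nabla(a\cdot\xi)\cdot\nabla(a\cdot\xi)$ is a non-negative quadratic form on $\R^4$ with trace $Q$. Its integral over any ball of radius $\gamma/80$ is therefore at least $\gamma^6Q/C$. Now integrate Lemma \ref{lem:linear} over $p\in\mathcal P$. Since $\{z_p>0\}\subset\{\omega>\kappa\}$ for these $p$, Fubini's theorem gives the claim.
\end{proof}

\subsection{De Giorgi's truncation on the graph}

We use the isoperimetric inequality of Federer and Fleming \cite{FF} in the following form. A compactly supported integral $2$-cycle $Z$ in $\R^4$ bounds an integral $3$-current of mass at most $C\,\mathbf M(Z)^{3/2}$. By projection, this current can be taken in the convex hull of the support of $Z$.

\begin{lemma}\label{lem:iso}
Assume that $|b|\le1$ and $|f|\le1$ in $B_1$. Let $\tilde\zeta\in C_c^\infty(B_1\times(-1,1))$ and $\zeta(x):=\tilde\zeta(x,u(x))$. Then
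\[
\mu(\{\zeta\ge1\})^{2/3}\le C\int|\nabla_{x,y}\tilde\zeta|(x,u(x))\dmu.
\]
\end{lemma}

\begin{proof}
The area element of the graph of $u$ is at most $3m\dx$. By the coarea formula and Sard's theorem, there is a regular value $h\in(0,1)$ of $\zeta$ such that the graph $\Gamma$ of $u$ over $\{\zeta>h\}$ satisfies
\[
\mathcal H^2(\partial\Gamma)\le C\int|\nabla_{x,y}\tilde\zeta|\dmu.
\]
The field $Y(x,y):=(-\sigma(x),\,4-yf(x))$ is divergence-free in $B_1\times(-1,1)$, and $|Y|\le6$ there. On $\Gamma$, \eqref{eq:defect} gives
\[
Y\cdot(-\nabla u,1)=\sigma\cdot\xi-\sigma\cdot b+4-uf\ge m.
\]
So $\mu(\{\zeta>h\})$ is at most the flux of $Y$ through $\Gamma$. This flux equals the flux through any integral current with the same boundary and with compact support in the convex set $B_1\times(-1,1)$. By the isoperimetric inequality it is at most $C\,\mathcal H^2(\partial\Gamma)^{3/2}$.
\end{proof}

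\begin{proof}[Proof of Proposition \ref{prop:DG}]
We first check that
\begin{equation}\label{eq:gradomega}
m|\nabla\omega|^2\le C(Q+1)\quad\text{on }\{0<\omega\le2\tau\}.
\end{equation}
For type (I) this follows from \eqref{eq:Q}. For type (II) we have $V\le1$ on this set. Then $m^s\le2$ and $\A\ge2^{-3/2}I$ by \eqref{eq:A}, which gives \eqref{eq:gradomega}.

For $j\ge0$ set
\[
\kappa_j:=(2-2^{-j})\tau,\qquad r_j:=\tfrac12+2^{-j-1},\qquad Y_j:=\mu(\mathcal C_{r_j}\cap\{\omega>\kappa_j\}).
\]
Let $\gamma_j:=(\kappa_{j+1}-\kappa_j)/2=2^{-j-2}\tau$. Choose a smooth $\chi_j\colon\R\to[0,1]$ that vanishes on $(-\infty,\kappa_j+\gamma_j]$, equals $1$ on $[\kappa_{j+1},\infty)$, and satisfies $|\chi_j'|\le2/\gamma_j$. Choose $\tilde\eta_j\in C_c^\infty(B_{r_j}\times(-r_j,r_j))$ with values in $[0,1]$, equal to $1$ on $B_{r_{j+1}}\times(-r_{j+1},r_{j+1})$, and with $|\nabla\tilde\eta_j|\le C2^j$. Put $\eta_j(x):=\tilde\eta_j(x,u(x))$.

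By \eqref{eq:gradomega}, Lemma \ref{lem:trunc} and \eqref{eq:R},
\[
\int_{\{\kappa_j+\gamma_j\le\omega\le\kappa_{j+1}\}}|\nabla\omega|^2\eta_j^2\dmu\le C\gamma_j^{-6}4^jY_j.
\]
We apply Lemma \ref{lem:iso} to $\tilde\zeta(x,y)=\chi_j(\omega(x))\tilde\eta_j(x,y)$. The Cauchy--Schwarz inequality yields
\[
Y_{j+1}^{2/3}\le C\big(\gamma_j^{-4}2^j+2^j\big)Y_j\le C\tau^{-4}32^jY_j.
\]
This recursion is superlinear, so $Y_j\to0$ if $Y_0$ is smaller than a constant $\varepsilon_*(\tau)$. In that case $\mu(\mathcal C_{1/2}\cap\{\omega>2\tau\})=0$. As $\omega$ is continuous and $\mathcal C_{1/2}$ is an open neighbourhood of $0$, we obtain $\omega(0)\le2\tau$.
\end{proof}

Under the assumptions on $(u,b,f)$ in Proposition \ref{prop:DG}, we also have the density bound
\begin{equation}\label{eq:density}
\mu(\mathcal C_1)>\varepsilon_*(1/4).
\end{equation}
Otherwise the proposition would give $\sigma(0)\cdot e\ge1/2$ for every unit vector $e$, which is impossible.

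\section{Limits of admissible sequences}\label{sec:limits}

In this section $(u_k,b_k,f_k)$ is an admissible sequence. After passing to a subsequence, $\sigma_k$ converges weakly$^*$ in $L^\infty_\loc(\R^3)$ to a field $\sigma_\infty$ with $|\sigma_\infty|\le1$ and $\divx\sigma_\infty=0$. We pass to further subsequences without changing the notation.

\subsection{Volume estimates}

Let $\zeta\in C_c^\infty(\R^3)$, $L>0$ and $e\in\R^3$. For large $k$, testing \eqref{eq:relaxed} with $\zeta T_L(u_k)$ gives
\begin{equation}\label{eq:window}
\int_{\{|u_k|<L\}}\zeta\,(\sigma_k-e)\cdot(\xi_k-b_k)\dx=-\int T_L(u_k)\big((\sigma_k-e)\cdot\nabla\zeta-f_k\zeta\big)\dx.
\end{equation}

\begin{lemma}\label{lem:volume}
For all $\rho,L>0$,
\begin{align}
\limsup_{k\to\infty}\mu_k(B_\rho\cap\{|u_k|<L\})&\le C(L\rho^2+\rho^3),\label{eq:vol1}\\
\limsup_{k\to\infty}\mu_k(B_\rho\cap\{|u_k|<L\}\cap\{V_k\ge1\})&\le CL\rho^2.\label{eq:vol2}
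\end{align}
\end{lemma}

\begin{proof}
Use \eqref{eq:window} with $e=0$ and a standard cutoff between $B_\rho$ and $B_{2\rho}$. Since $\sigma_k\cdot\xi_k=m_k|\sigma_k|^2$, we get
\[
\limsup_{k\to\infty}\int_{B_\rho\cap\{|u_k|<L\}}m_k|\sigma_k|^2\dx\le CL\rho^2.
\]
Now \eqref{eq:vol1} follows from \eqref{eq:defect}. Estimate \eqref{eq:vol2} follows because $|\sigma_k|^2\ge1/2$ where $V_k\ge1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:elastic}}

By \eqref{eq:m}, for every $\delta>0$,
\[
\int_{\mathcal C_K^k}(m_k-1)\dx\le\Big(\delta+\frac1{s_k}\Big)|B_K|+\mu_k(\mathcal C_K^k\cap\{V_k>1+\delta\}).
\]
Thus \eqref{eq:elastic} implies
\begin{equation}\label{eq:m1}
\int_{\mathcal C_K^k}(m_k-1)\dx\to0\quad\text{for every }K\ge1.
\end{equation}
In particular, \eqref{eq:density} gives $\liminf_k|\mathcal C_1^k|>0$.

Fix $\rho\ge1$, and put $K:=\rho+3$ and $w_k:=T_K(u_k)$. By \eqref{eq:m1}, $(|\nabla w_k|-1)_+\to0$ in $L^1(B_K)$. So a subsequence of $w_k$ converges in $L^1(B_K)$ to a $1$-Lipschitz function $w$. Since $\liminf_k|\mathcal C_1^k|>0$, we have $|w|\le1$ at some point of $B_1$. Hence $|w|\le K-1$ in $B_\rho$, and therefore
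\[
|B_\rho\cap\{|u_k|\ge K\}|\to0.
\]
On $\mathcal C_K^k$ we have $|\sigma_k-\nabla w_k|\le(m_k-1)+|b_k|$. On $\{|u_k|\ge K\}$ we have $\nabla w_k=0$ almost everywhere. Consequently
\[
\sigma_k-\nabla w_k\to0\quad\text{in }L^1(B_\rho),
\]
and $\sigma_\infty=\nabla w$ in $B_\rho$. As $\rho$ is arbitrary, $\sigma_\infty$ is bounded, curl-free and divergence-free in $\R^3$. By Liouville's theorem it is a constant $e$.

For $\zeta\in C_c^\infty(B_\rho)$, equation \eqref{eq:relaxed} gives
\[
\lim_{k\to\infty}\int\zeta|\sigma_k|^2\dx=\lim_{k\to\infty}\int\zeta\,\sigma_k\cdot\nabla w_k\dx=-\int w\,e\cdot\nabla\zeta\dx=|e|^2\int\zeta\dx.
\]
Hence $\sigma_k\to e$ strongly in $L^2_\loc(\R^3)$. Since $|\xi_k-\sigma_k|\le m_k-1$, \eqref{eq:m1} also gives $\int_{\mathcal C_1^k}|\xi_k-e|\dx\to0$. Finally, by \eqref{eq:m1} again, $\mu_k$ and the Lebesgue measure differ by $o(1)$ on subsets of $\mathcal C_1^k$. So the sequence flattens to $e$. \qed

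\subsection{A rigidity lemma}

\begin{lemma}\label{lem:rigid}
Let $\sigma\in L^\infty(\R^3;\R^3)$ satisfy $|\sigma|\le1$ and $\divx\sigma=0$. Assume that a non-constant function $v\in BV_\loc(\R^3)$ satisfies
\begin{equation}\label{eq:calib}
\int\eta\,\mathrm d|Dv|\le-\int v\,\sigma\cdot\nabla\eta\dx\quad\text{for all non-negative }\eta\in C_c^1(\R^3).
\end{equation}
Then $\sigma$ is a constant unit vector.
\end{lemma}

\begin{proof}
By mollifying $\sigma$, we see that every set $E'$ of locally finite perimeter satisfies
\begin{equation}\label{eq:calib2}
-\int_{E'}\sigma\cdot\nabla\eta\dx\le\int\eta\,\mathrm d|D\mathbf 1_{E'}|\quad\text{for all non-negative }\eta\in C_c^1(\R^3).
\end{equation}
By the coarea formula and \eqref{eq:calib}, equality holds in \eqref{eq:calib2} for almost every superlevel set of $v$. This is true first for $\eta$ in a countable dense family, and then for all $\eta$. Choose such a superlevel set $E$ with $|E|>0$ and $|\R^3\setminus E|>0$.

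If $E'$ differs from $E$ in a bounded set, take $\eta=1$ in a neighbourhood of the closure of that set. Then the left-hand side of \eqref{eq:calib2} is the same for $E'$ and $E$. Hence $E$ is locally perimeter minimizing in $\R^3$. Every non-trivial such set in $\R^n$, $n\le7$, is a half-space \cite[Theorem 17.3]{G}. After a rigid motion, $E=\{x_3>0\}$.

Equality in \eqref{eq:calib2} and $\divx\sigma=0$ now give
\[
\int_{\{x_3>0\}}(\sigma-e_3)\cdot\nabla\eta\dx=\int_{\{x_3<0\}}(\sigma-e_3)\cdot\nabla\eta\dx=0.
\]
By linearity and approximation, this holds for every compactly supported Lipschitz function $\eta$. Write $x=(x',x_3)$ and $\sigma=(\sigma',\sigma^3)$, and take $\eta=(h-|x_3|)_+\zeta(x')^2$ with $\zeta\in C_c^\infty(\R^2)$. Using $|\sigma'|^2\le2(1-\sigma^3)$, we find
\begin{align*}
J:=\int_{\{|x_3|<h\}}(1-\sigma^3)\zeta^2\dx&\le2h\int_{\{|x_3|<h\}}|\sigma'|\,|\zeta|\,|\nabla\zeta|\dx\\
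&\le2h\,(2J)^{1/2}\Big(2h\int_{\R^2}|\nabla\zeta|^2\,\mathrm dx'\Big)^{1/2}.
\end{align*}
Thus $J\le16h^3\int_{\R^2}|\nabla\zeta|^2\,\mathrm dx'$. In $\R^2$ we can take $\zeta=1$ on any given disc with arbitrarily small Dirichlet integral. Hence $\sigma^3=1$ almost everywhere, that is, $\sigma=e_3$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plastic}}

Let $K$ and $\delta$ be as in \eqref{eq:plastic}. Choose smooth functions $\chi,\phi\colon\R\to[0,1]$ such that $\chi=0$ on $(-\infty,1+2\delta]$, $\chi=1$ on $[1+3\delta,\infty)$, $\phi=1$ on $[-K,K]$, and $\phi$ is supported in $(-2K,2K)$. We consider the truncated gradients
\[
M_k:=\chi(V_k)\,\phi(u_k)\,\xi_k.
\]
By \eqref{eq:vol1}, they are bounded in $L^1_\loc(\R^3)$. By \eqref{eq:plastic} and \eqref{eq:m},
\begin{equation}\label{eq:mass}
\inf_k\int_{B_K}|M_k|\dx>0.
\end{equation}

\medskip
\noindent\emph{Step 1. For every $\rho\ge1$,}
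\begin{equation}\label{eq:Qzero}
\int_{B_\rho\cap\{V_k\ge1+2\delta\}}Q_k\,\phi(u_k)^2\dx\to0.
\end{equation}
Fix an integer $\ell\ge1$. Let $\zeta$ equal $1$ in $B_\rho$, vanish outside $B_{2^\ell\rho}$, and be an affine function of $\log|x|$ in between. Apply Lemma \ref{lem:trunc} with $\omega=V_k$ (type (II) with $e=0$), $\kappa=1+\delta$, $\gamma=\delta$, and $\eta=\zeta\,\phi(u_k)$.

On $\{V_k>1+\delta\}$ we have $m_k^{2-s_k}\le(1+\delta)^{2-s_k}\to0$. By \eqref{eq:vol1} and admissibility, the contributions of all terms on the right-hand side of \eqref{eq:R} except the first therefore tend to zero. For the first term we have $|\nabla\zeta|\le C/(\ell|x|)$, and we use \eqref{eq:vol2} on each of the $\ell$ dyadic annuli. This gives
\[
\limsup_{k\to\infty}\int_{\{V_k>1+\delta\}}|\nabla\zeta|^2\phi(u_k)^2\dmu_k\le\frac C{\ell^2}\cdot\ell K=\frac{CK}\ell.
\]
So the upper limit in \eqref{eq:Qzero} is at most $C\delta^{-6}K/\ell$. Let $\ell\to\infty$.

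\medskip
\noindent\emph{Step 2. We have $\curl M_k\to0$ in $L^1_\loc(\R^3)$.} Since $\nabla u_k=\xi_k-b_k$,
\[
\curl M_k=\chi'(V_k)\phi(u_k)\,\nabla V_k\times\xi_k-\chi(V_k)\phi'(u_k)\,b_k\times\xi_k+\chi(V_k)\phi(u_k)\curl b_k.
\]
Where $\chi'(V_k)\ne0$ we have $V_k\le2$ and $m_k\le3$. There \eqref{eq:Q} gives $|\nabla V_k\times\xi_k|\le CQ_k^{1/2}$, so the first term tends to zero by Step 1. The other two terms tend to zero by \eqref{eq:vol1} and admissibility.

\medskip
\noindent\emph{Step 3. The field $\sigma_\infty$ is a constant unit vector.} We use the averaged Poincar\'e homotopy formula \cite[Section 4]{IL}. In each ball $B_\rho$ it gives a decomposition
\[
M_k=\nabla v_k+N_k,\qquad|N_k(x)|\le C\int_{B_\rho}\frac{|\curl M_k(y)|}{|x-y|^2}\,\mathrm dy.
\]
By Step 2, $N_k\to0$ in $L^1(B_\rho)$. After subtracting its mean, $v_k$ is bounded in $W^{1,1}(B_\rho)$. So a subsequence converges in $L^1(B_\rho)$ to a function $v\in BV(B_\rho)$, and $Dv$ is the weak$^*$ limit of $M_k$. Taking a diagonal subsequence and adjusting additive constants, we obtain one function $v\in BV_\loc(\R^3)$.

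Where $M_k\ne0$, the vectors $M_k$ and $\sigma_k$ point in the same direction, and $|\sigma_k|\ge1-1/s_k$ by \eqref{eq:m}. Hence, for non-negative $\eta\in C_c^1(B_\rho)$,
\begin{align*}
\int\eta|M_k|\dx&=\int\eta\,\sigma_k\cdot\nabla v_k\dx+o(1)\\
&=\int v_k(f_k\eta-\sigma_k\cdot\nabla\eta)\dx+o(1)\longrightarrow-\int v\,\sigma_\infty\cdot\nabla\eta\dx.
\end{align*}
Lower semicontinuity gives \eqref{eq:calib} for $\sigma_\infty$ and $v$. If $\eta=1$ on $B_K$, then the limit is positive by \eqref{eq:mass}, so $v$ is not constant. By Lemma \ref{lem:rigid}, $\sigma_\infty$ is a constant unit vector $e$. Since $|\sigma_k-e|^2\le2(1-\sigma_k\cdot e)$, it follows that $\sigma_k\to e$ strongly in $L^2_\loc(\R^3)$.

\medskip
\noindent\emph{Step 4. The sequence flattens to $e$.} Use \eqref{eq:window} with this $e$, with $L=1$, and with a non-negative $\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. By Step 3 and admissibility,
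\[
\int_{\{|u_k|<1\}}\zeta\,(\sigma_k-e)\cdot\xi_k\dx\to0.
\]
Moreover,
\[
m_k(1-\sigma_k\cdot e)=(\sigma_k-e)\cdot\xi_k+m_k(1-|\sigma_k|^2).
\]
The last term tends to zero in $L^1(B_2)$, by \eqref{eq:defect} and Step 3. Therefore
\[
\int_{\mathcal C_1^k}(1-\sigma_k\cdot e)\dmu_k\to0,
\]
and Chebyshev's inequality completes the proof. \qed

\section{Appendix: Lipschitz bounds for the relaxed problem}\label{sec:appendix}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
We may assume that $B=B_\rho$. Note that $\rho\le1$. Let $0<\lambda\le1/(1+\|v\|_\infty)$. For $t\in[0,1]$, consider the problem
\begin{equation}\label{eq:family}
-\divx S_s(\nabla u+tb)+\lambda u=tf\quad\text{in }B,\qquad u=tv\quad\text{on }\partial B.
\end{equation}
We prove $C^1$-bounds for solutions $u\in C^{2,\alpha}(\overline B)$ that are uniform in $t$. Such solutions are smooth in $B$.

Let $C_0:=1+\|\nabla v\|_\infty+\|D^2v\|_\infty+\|b\|_\infty+\|Db\|_\infty$ and $K:=3C_0$. Put
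\[
w:=tv+K\,\frac{\rho^2-|x|^2}{2\rho}.
\]
The symmetric part of $D(\nabla w+tb)$ is at most $-(K/\rho-C_0)I$. Also $m_s(\nabla w+tb)\le K+C_0$. Since $\operatorname{tr}\A\ge2/m$ by \eqref{eq:A}, we get
\[
-\divx S_s(\nabla w+tb)\ge\frac{2(K/\rho-C_0)}{K+C_0}\ge\frac1\rho\ge\|f\|_\infty+1.
\]
As $\lambda w\ge-1$, the function $w$ is a supersolution of \eqref{eq:family}. Since $\lambda>0$, the difference $u-w$ cannot have a positive interior maximum. The symmetric argument gives a lower barrier, and so
\[
|u-tv|\le K\,\frac{\rho^2-|x|^2}{2\rho}\le K\quad\text{in }B,\qquad|\nabla u|\le K+C_0\quad\text{on }\partial B.
\]

Next let $\xi:=\nabla u+tb$, and suppose that $V=|\xi|$ attains a positive maximum at an interior point. Write $c_{ij}:=\partial_i\xi^j-\partial_j\xi^i=t(\partial_ib^j-\partial_jb^i)$, and sum over repeated indices. At the maximum point $\nabla V=0$. Hence $\beta:=(\xi\cdot\nabla)\xi$ has components $\beta^j=\xi^ic_{ij}$, and it is orthogonal to $\xi$. Applying $\xi\cdot\nabla$ to the equation $\A_{jl}\partial_j\xi^l=\lambda u-tf$ gives
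\[
\xi\cdot\nabla(\lambda u-tf)=\A_{jl}\,\xi^i\partial_i\partial_j\xi^l+(\xi\cdot\nabla\A_{jl})\,\partial_j\xi^l.
\]
The first term on the right equals
\[
\A_{jl}\partial_j\partial_l(V^2/2)-Q+\A_{jl}\,\xi^i\partial_jc_{il}.
\]
By \eqref{eq:Abounds}, it is at most $C_1:=C\|D^2b\|_\infty$. For the second term, \eqref{eq:A} and $\nabla V=0$ give
\[
\xi\cdot\nabla\A=-\frac{1-m^{-s}}{mV}\,(\beta\otimes\nu+\nu\otimes\beta).
\]
We have $\beta^j\nu^l\partial_j\xi^l=\beta\cdot\nabla V=0$ and $\nu^j\beta^l\partial_j\xi^l=|\beta|^2/V$. So the second term is non-positive. Using $\nabla u=\xi-tb$, we conclude that at the maximum point
\[
\lambda V^2\le\big(\lambda\|b\|_\infty+\|\nabla f\|_\infty\big)V+C_1.
\]
Combining this with the boundary estimate, we obtain
\[
\lambda\|\nabla u\|_\infty\le\|\nabla f\|_\infty+\sqrt{\lambda C_1}+\lambda(K+3C_0).
\]
For small $\lambda$ the right-hand side is at most $\|\nabla f\|_\infty+1$.

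For fixed $s$ and $\lambda$, problem \eqref{eq:family} is uniformly elliptic on the range of gradients just found. The global $C^{1,\alpha}$-estimate for quasilinear equations and the Schauder estimate \cite[Chapters 13 and 6]{GT} then bound $u$ in $C^{2,\alpha}(\overline B)$, uniformly in $t$. The linearized operator $-\divx(\A\nabla\,\cdot\,)+\lambda$ with Dirichlet conditions is invertible, and $u=0$ solves the problem for $t=0$. The continuity method yields a solution for $t=1$, and it satisfies the stated bounds.
\end{proof}

\end{document}
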